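# Universality of the range of random analytic functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\xi_0,\xi_1,\ldots$ be nondegenerate independent identically distributed complex random variables with $\mathbb E\log(1+|\xi_0|)<\infty$, and let $\sum w_nz^n$ converge in the unit disk. Suppose that the series $\sum\pm w_nz^n$ with random signs is unbounded. We show that, with probability 1, the function
$$\mathbf G(z)=\sum_{n=0}^\infty\xi_nw_nz^n$$
takes every complex value in every neighborhood of every point of the unit circle. No regularity of the $w_n$ and no symmetry or continuity of the law of $\xi_0$ is assumed. The same conclusion holds for every unbounded Taylor series with independent symmetric coefficients, and the constant values may be replaced by arbitrary polynomials. In particular, a Taylor series with random signs is almost surely bounded or almost surely onto. This settles Kahane's problem on the range of random Taylor series for all symmetric laws, including discrete ones.

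## 1. Introduction

### 1.1. Statement of the problem

Let $w_0,w_1,\ldots$ be complex numbers with $\limsup|w_n|^{1/n}\le1$, and let $\varepsilon_0,\varepsilon_1,\ldots$ be independent random signs. The *Rademacher series*
$$\mathbf R(z)=\sum_{n=0}^\infty\varepsilon_nw_nz^n$$
is analytic in the unit disk $\mathbb D$. We ask for which $b\in\mathbb C$ the function $\mathbf R-b$ has zeros, where these zeros lie, and whether the answer changes when the signs are replaced by other independent identically distributed (i.i.d.) variables $\xi_n$.

Questions of this kind go back to Littlewood and Offord [8], who considered entire functions. Kabluchko and Zaporozhets [5] studied families of series whose deterministic coefficients have an exponential profile. They proved that the limiting distribution of the zeros is the same for all nondegenerate $\xi_n$ with a finite logarithmic moment; see [1] for almost sure convergence. The reason is that the logarithm of the modulus of the function has a large deterministic leading term. If $\sum|w_n|^2<\infty$, there is no such term, since $\mathbf R$ has finite boundary values almost everywhere. In this case even the existence of zeros is in question.

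If $\sum|w_n|^2=\infty$, the range is known to be the whole plane for symmetric laws. For Steinhaus and Gaussian coefficients this is due to Offord [15] and Kahane [6]. The case of signs, posed in [6, p. xii], was settled about forty years after Offord's paper by Nazarov, Nishry and Sodin [12]. However, the only evident obstruction to being onto is boundedness, and many square summable series are unbounded. Kahane asked whether every unbounded Gaussian series is onto; see [12, Question 1.4] and the introduction of [14]. Murai's theorem [10] gives a positive answer for series with Hadamard gaps. Nishry and Paquette [14] proved that an unbounded series with rotationally invariant coefficients has dense range, and that it is onto if the coefficients are complex Gaussian with sufficiently regular variances. For signs we are not aware of a proof even of density.

We show that boundedness is the only obstruction, and that rotational invariance plays no role. One condition on $(w_n)$ gives the conclusion for the whole class of laws considered in [5].

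Sections 2.1–2.3 contain the results for signs, for i.i.d. multipliers and for symmetric coefficients. All of them follow from Theorem 2.5, which is stated in Section 2.4. The deductions are in Section 3, and Theorem 2.5 is proved in Section 4.

### 1.2. Notation

We write $D(z,\rho)$ for the open disk with center $z$ and radius $\rho$, and $\mathbb D_r=D(0,r)$. The normalized Lebesgue measure on $\mathbb T=\mathbb R/2\pi\mathbb Z$ is denoted by $m$. Put $\log^-x=\max(0,-\log x)$. The symbol $\|\cdot\|_2$ denotes the norm in $\ell^2$ or in the Hardy space $H^2$. The letters $c,C$ denote positive constants which may change from line to line.

An analytic function $F$ on $\mathbb D$ has the *covering property* if, for every polynomial $p$, the zeros of $F-p$ accumulate at every point of the unit circle. Such a function takes each complex value infinitely often near each boundary point.

## 2. Statement of results

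### 2.1. Random signs

By the zero–one law, $\mathbf R$ is almost surely (a.s.) bounded or a.s. unbounded on $\mathbb D$. By the theorem of Marcus and Pisier [9, Chapter I], it is bounded if and only if
$$\sum_n|w_n|^2<\infty\quad\text{and}\quad\int_0^1\Big(\log\frac1{m\{\theta:\sum_n|w_n|^2|e^{in\theta}-1|^2<s^2\}}\Big)^{1/2}ds<\infty.\tag{2.1}$$

**Theorem 2.1.** *The following are equivalent:*

1. *$\mathbf R(\mathbb D)=\mathbb C$ with positive probability.*
2. *With probability 1, $\mathbf R$ has the covering property.*
3. *Condition (2.1) fails.*

The exceptional null set in statement 2 depends neither on the polynomial nor on the boundary point.

### 2.2. Identically distributed multipliers

A random variable is *nondegenerate* if it is not a.s. constant.

**Theorem 2.2.** *Let $\xi_0,\xi_1,\ldots$ be nondegenerate i.i.d. complex random variables with $\mathbb E\log(1+|\xi_0|)<\infty$. Let $\limsup|w_n|^{1/n}\le1$, and suppose that (2.1) fails. Then $\mathbf G(z)=\sum\xi_nw_nz^n$ has the covering property with probability 1.*

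If $\xi_0$ is centered with finite variance and (2.1) holds, then $\mathbf G$ is a.s. bounded [9, Chapter I]. For these laws the condition on $(w_n)$ is therefore also necessary.

**Example 2.3.** Let $w_n=n^{-1/2}(\log n)^{-\alpha}$ for $n\ge2$. Condition (2.1) holds exactly when $\alpha>1$. Thus $\mathbf R$ is onto if and only if $\alpha\le1$; the result of [12] covers $\alpha\le1/2$. For $\alpha\le1$ the series remains onto if the signs are replaced by real Gaussian variables, or by fair coins with values $0$ and $1$.

### 2.3. Symmetric coefficients

For symmetric coefficients, neither a common law nor a moment condition is needed.

**Theorem 2.4.** *Let $X_0,X_1,\ldots$ be independent symmetric complex random variables such that $F(z)=\sum X_nz^n$ converges in $\mathbb D$ a.s. Then either $F$ is a.s. bounded, or $F$ a.s. has the covering property.*

### 2.4. The general result

Let $X_0,X_1,\ldots$ be independent complex random variables. We make the following assumptions.

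- **(A1)** The series $F(z)=\sum_{n\ge0}X_nz^n$ converges in $\mathbb D$ a.s.
- **(A2)** There is $\kappa\in(0,1]$ such that $\mathbb P[|X_n-x|\ge\kappa|x|]\ge\kappa$ for all $n$ and all $x\in\mathbb C$.
- **(A3)** For every deterministic analytic function $g$ on $\mathbb D$, the function $F-g$ is a.s. unbounded.

Assumption (A2) is a scale invariant form of nondegeneracy. It allows $X_n=0$. Assumption (A3) says that the unboundedness comes from the randomness.

**Theorem 2.5.** *Under assumptions (A1)–(A3), the function $F$ has the covering property with probability 1.*

We do not know whether (A2) can be omitted.

## 3. Proofs: Special cases

*Proof of Theorem 2.4.* Boundedness of $F$ is a tail event, so we may assume that $F$ is a.s. unbounded. Since $\max(|X_n-x|,|-X_n-x|)\ge|x|$, assumption (A2) holds with $\kappa=1/2$. If $F-g$ were bounded with positive probability, it would be bounded a.s. By symmetry the same would hold for $-F-g$, and hence for $F$. This proves (A3). ∎

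*Proof of Theorem 2.1.* Combine Theorem 2.4 with the criterion (2.1). ∎

*Proof of Theorem 2.2.* Put $X_n=\xi_nw_n$. The logarithmic moment gives $\limsup|\xi_n|^{1/n}\le1$ a.s., so (A1) holds.

Choose distinct points $x_1,x_2$ in the support of $\xi_0$, and put $\rho=|x_1-x_2|/4$. For every $x$, one of the two disks $D(x_i,\rho)$ is at distance at least $\max(\rho,|x|-C)\ge c|x|$ from $x$. Both disks have positive probability. This gives (A2) for $\xi_n$, and hence for $\xi_nw_n$.

Suppose that (A3) fails. Then $\sum(\xi_n-\xi_n')w_nz^n$ is a.s. bounded, where $(\xi_n')$ is an independent copy. By symmetry and the contraction principle [6, Chapter 2], so is $\sum\varepsilon_n\chi_nw_nz^n$, where $\chi_n=\mathbf 1\{|\xi_n-\xi_n'|\ge\rho\}$. The criterion (2.1) is valid for all nondegenerate symmetric i.i.d. multipliers of finite variance [9, Chapter I], in particular for $\varepsilon_n\chi_n$. Hence (2.1) holds, a contradiction. ∎

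## 4. Proofs: General results

### 4.1. Method of proof of Theorem 2.5

Let $(X_n')$ and $(X_n'')$ be independent copies of the coefficient sequence. Put $a_n=(X_n'-X_n'')/2$ and $F_0(z)=\frac12\sum(X_n'+X_n'')z^n$. With independent signs $\varepsilon_n$, we may realize $F$ as
$$F(z)=F_0(z)+\sum_n\varepsilon_na_nz^n.\tag{4.1}$$
By (A3) and Fubini's theorem, $\sum a_nz^n$ is a.s. unbounded. So is $\sum\varepsilon_na_nz^n$, which has the same law. Assumption (A2) is used only through its consequence
$$\mathbb E\min(1,|a_n|^2/y^2)\ge\tfrac{\kappa^3}4\,\mathbb E\min(1,|X_n|^2/y^2),\qquad y>0.\tag{4.2}$$
In particular, either $\sum|a_n|^2=\infty$ a.s., or $\sum|X_n|^2<\infty$ a.s. In the second case $a\in\ell^2$ and $F_0\in H^2$ a.s.

The first case follows from an estimate for small values of $F-p$ (Sections 4.2 and 4.3). The second case is the main one. We convert unboundedness into the existence of a subgaussian multiplier (Section 4.4). Using it, we find for every $p$ a set of points on a suitable circle where $F$ is very close to $p$ (Sections 4.5–4.7). Successive correction of partial sums is familiar from lacunary series and is also the basis of [14].

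It remains to pass from approximate solutions to exact ones (Section 4.8). If $F'$ can be kept large at these points, Harnack's inequality does this. Otherwise the frequencies are spread over many scales. Then a Brownian path leaves the set where $F-p$ is small with a probability which is too high for $\log|F-p|$ to be harmonic.

We use the following known inequalities.

**Turán–Nazarov inequality** [11]. There is an absolute constant $C_T\ge1$ such that, for every trigonometric polynomial $P$ with at most $q$ nonzero coefficients and every $E\subset\mathbb T$ of positive measure,
$$\max_n|\hat P(n)|\le(C_T/m(E))^q\sup_E|P|.\tag{4.3}$$

**Kolmogorov–Rogozin inequality** (in the form due to Esseen [2], applied to real or imaginary parts). For $(d_n)\in\ell^2$, $x\in\mathbb C$ and $y>0$,
$$\mathbb P\Big[\Big|\sum\varepsilon_nd_n-x\Big|\le y\Big]\le C\Big(\sum\min(1,|d_n|^2/y^2)\Big)^{-1/2}.\tag{4.4}$$

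**Talagrand's inequality** [7, Chapter 4]. If $\varphi$ is convex and $\Lambda$-Lipschitz on a Euclidean space, then
$$\mathbb P[|\varphi(\varepsilon)-\operatorname{Med}\varphi(\varepsilon)|\ge x]\le4e^{-x^2/(16\Lambda^2)}.\tag{4.5}$$

**Hoeffding's inequality.** If $Y=\sum\varepsilon_nd_n$ and $\sum|d_n|^2\le V$, then
$$\mathbb P[|Y-\mathbb EY|>x]\le4e^{-x^2/(4V)},\qquad\mathbb Ee^{|Y|^2/(4V)}\le2.\tag{4.6}$$
The first bound also holds for independent biased signs.

### 4.2. Small values

For symmetric coefficients and constant $p$, estimates of the following type are in [12]. The combination of (4.3) with anticoncentration of random sums is used in [13].

**Lemma 4.1.** *Let $q\in\mathbb N$, $0<\varrho<1$, $\sum|d_n|<\infty$ and $\sum\min(1,|d_n|^2/\varrho^2)\ge2q$. For every measurable $g:\mathbb T\to\mathbb C$,*
$$\mathbb E\,m\Big\{\theta:\Big|g(\theta)+\sum\varepsilon_nd_ne^{in\theta}\Big|\le\varrho^3\Big\}\le2^{-q}+C3^q\varrho^{1/q}.$$

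*Proof.* Suppose that there are $q$ indices with $|d_n|\ge\varrho^2$. Consider the nontrivial combinations of the corresponding terms $d_ne^{in\theta}$ with coefficients $0,\pm1$. By (4.3), all of them exceed $\varrho^3$ in modulus outside a set of measure $3^qC_T\varrho^{1/q}$. For $\theta$ outside this set, and given the other signs, at most one of the $2^q$ choices of these signs produces the event.

If there are fewer than $q$ such indices, then $\sum_{|d_n|<\varrho^2}|d_n|^2\ge\varrho^2$. Inequality (4.4) with $y=\varrho^2$ gives the bound $C\varrho$. ∎

Fix an integer $d\ge1$. Put $\Psi(x)=\exp(x^{1/4})$ and
$$M(r)=\sup_{\deg p\le d}\int_{\mathbb T}\Psi\big(\log^-|(F-p)(re^{i\theta})|\big)\,dm.$$
By Fatou's lemma the supremum can be taken over a countable set.

**Proposition 4.2.** *For every deterministic sequence $r_i\uparrow1$, with probability 1,*
$$\int_{1/2}^1M(r)\,dr<\infty\qquad\text{and}\qquad\liminf_{i\to\infty}M(r_i)<\infty.\tag{4.7}$$

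*Proof.* Let $\Omega_j$ be the event that $|X_n|\ge1/j$ for some $d<n\le j$. By (A3), $\mathbb P[\Omega_j]\to1$. Put $E_p=\{\theta:|(F-p)(re^{i\theta})|<e^{-x}\}$. We show that, uniformly in $r\in[1/2,1)$,
$$\mathbb E\Big[\sup_{\deg p\le d}m(E_p);\ \Omega_j\Big]\le C\exp(-cx^{1/3}),\tag{4.8}$$
with constants depending on $j,d,\kappa$. Integration against $d\Psi(x)$ then gives $\sup_r\mathbb E[M(r);\Omega_j]<\infty$, and (4.7) follows from Fubini's theorem and Fatou's lemma.

Let $x$ be large. Put $q=\lfloor x^{1/3}\rfloor$, $y=e^{-x/10}$ and
$$Y=\sum_{n>d}\min(1,|X_n|^2r^{2n}/y^2).$$
By (A1), $Y$ is a.s. finite, and hence $\mathbb EY<\infty$.

*Case 1: $\mathbb EY\le32\kappa^{-3}q$.* Since $\mathbb Ee^Y\le e^{2\mathbb EY}$, we have $Y\le Cq$ outside an event of probability $e^{-q}$. Assume that $Y\le Cq$. The terms of $F(re^{i\theta})$ with $n>d$ and $|X_n|r^n<y$ have a sum of squared $L^2$ norm at most $Cqy^2$. This sum is at most $\sqrt y$ in modulus outside a set of measure $Cqy$.

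The rest of $F-p$ has at most $Cq+d+1$ terms. On $\Omega_j$ one of its coefficients has modulus at least $2^{-j}/j$, whatever $p$ is. By (4.3), it exceeds $2\sqrt y$ in modulus outside a set of measure $Ce^{-cx/q}$. This proves (4.8).

*Case 2: $\mathbb EY>32\kappa^{-3}q$.* For $s=(s_0,\ldots,s_d)\in\mathbb T^{d+1}$ let $\Delta_s=\prod_{l=0}^d(T_{s_l}-e^{ils_l})$, where $T_h$ is translation by $h$. This operator annihilates $p(re^{i\theta})$, and it multiplies $e^{in\theta}$ by
$$\Delta_n(s)=\prod_{l=0}^d(e^{ins_l}-e^{ils_l}).$$
By repeated use of the Cauchy–Schwarz inequality, the set of $(\theta,s)$ such that $\theta+\sum_{l\in S}s_l\in E_p$ for all $S\subset\{0,\ldots,d\}$ has measure at least $m(E_p)^{2^{d+1}}$. Therefore
$$\sup_pm(E_p)^{2^{d+1}}\le m^{\otimes(d+2)}\{(\theta,s):|\Delta_sF(re^{i\theta})|\le y^6\}.\tag{4.9}$$

For each $n>d$, the set where $|\Delta_n(s)|<y$ has measure at most $(d+1)y^{1/(d+1)}$. By Markov's inequality, for all $s$ outside a set of twice this measure, the indices with $|\Delta_n(s)|\ge y$ contribute at least half of $\mathbb EY$. Fix such an $s$, and put $d_n=a_nr^n\Delta_n(s)$ and $\varrho=y^2$.

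By (4.2), the sum $\sum\min(1,|d_n|^2/\varrho^2)$ has mean at least $4q$. By Chernoff's bound it is at least $2q$ outside an event of probability $e^{-q/2}$. Apply Lemma 4.1 conditionally on $F_0$ and $a$. It follows that the right-hand side of (4.9) has expectation at most $Ce^{-cq}$. Jensen's inequality gives (4.8). ∎

### 4.3. Localization and the divergent case

Fix $|\zeta|=1$ and $0<\rho<1/4$, and put $U=\mathbb D\cap D(\zeta,2\rho)$. Call a polynomial $p$ *omitted* if $F-p$ has no zeros in $U$. Countably many sets $U$ suffice, so it is enough to prove that a.s. no polynomial is omitted. This event is measurable by Hurwitz's theorem.

Suppose that (4.7) holds and that $p$ is omitted, with $\deg p\le d$. Put $f=F-p$. Since $\log^-|f|$ is integrable over $U$, there is $\rho'\in(3\rho/2,2\rho)$ such that it is integrable along $\mathbb D\cap\partial D(\zeta,\rho')$. Put $V_r=\mathbb D_r\cap D(\zeta,\rho')$ for $r<1$. The function $\log|f|$ is harmonic near the closure of $V_r$.

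Let $W$ be a Brownian motion started in $\mathbb D_r\cap D(\zeta,\rho)$, and let $T$ be its exit time from $V_r$. The exit distribution from $D(\zeta,\rho')$ has a uniformly bounded density. Hence
$$\mathbb E_W\big[\log^-|f(W_T)|;\ |W_T|<r\big]\le C_f,\tag{4.10}$$
where $C_f<\infty$ depends neither on $r$ nor on the starting point.

*Proof of Theorem 2.5 when $\sum|a_n|^2=\infty$ a.s.* By (4.1) and (4.4), for every $K$ we have $\mathbb P[|F(z)|\le K]\to0$ uniformly as $|z|\to1$. Choose a deterministic sequence $r_i\uparrow1$ such that a.s.
$$m\{\theta:|F(r_ie^{i\theta})|\le i\}\to0.$$
Suppose that $p$ is omitted. Start $W$ at $z_0=(1-\rho/2)\zeta$, and take $r=r_i$. For large $i$, the law of $W_T$ restricted to $\{|z|=r_i\}$ has total mass at least $c$ and density at most $C$. Thus $\mathbb E_W\log^+|f(W_T)|\to\infty$. On the other hand,
$$\mathbb E_W\log^+|f(W_T)|=\log|f(z_0)|+\mathbb E_W\log^-|f(W_T)|\le\log|f(z_0)|+C_f+CM(r_i).$$
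This contradicts (4.7), which a.s. holds for all $d$. ∎

From now on we are in the square summable case, and we condition on $F_0$ and $a$. Thus $F_0\in H^2$ and $a\in\ell^2$ are fixed, only the signs are random, $\sum\varepsilon_na_nz^n$ is a.s. unbounded, and (4.7) holds a.s. for every $d$ along some fixed sequence of radii.

### 4.4. A subgaussian multiplier

Call a complex sequence $(\beta_n)_{n\ge1}$ *subgaussian* if, for all finitely supported $\alpha$ and all $x>0$,
$$m\Big\{\theta:\Big|\sum\alpha_n\beta_ne^{in\theta}\Big|>x\|\alpha\|_2\Big\}\le2e^{-x^2}.\tag{4.11}$$
Then $|\beta_n|\le1$, and every sequence $b$ with $|b_n|\le|\beta_n|$ is subgaussian too. For $2^j\le n<2^{j+1}$, let $\sigma_n$ be the $\ell^2$ norm of $a$ restricted to $[2^j,2^{j+1})$.

The first assertion of the next lemma is one direction of Pisier's duality theorem; see [16] and [9]. We include the proof.

**Lemma 4.3.** *There is a subgaussian sequence $\beta\ge0$ such that $\sum|a_n|\beta_n=\infty$, and $\beta_n\sigma_n\ge c|a_n|$ for all $n\ge1$.*

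*Proof.* Let $\|\beta\|_*$ be the norm of the operator $\alpha\mapsto\sum\alpha_n\beta_ne^{in\theta}$ from $\ell^2$ to the Orlicz space with norm $\inf\{s:\int e^{|h|^2/s^2}dm\le2\}$. It depends only on the moduli $|\beta_n|$. If $\|\beta\|_*\le1$, then $\beta$ is subgaussian. If $\beta$ is subgaussian, then $\|\beta\|_*\le C$.

On $\mathbb C^N$ consider the norm $[\alpha]=\mathbb E\max_\theta|\sum_{n=1}^N\varepsilon_n\alpha_ne^{in\theta}|$. The norms $[a^{(N)}]$ of the truncations of $a$ are unbounded, since otherwise $\sum\varepsilon_na_nz^n$ would be a.s. bounded by Fatou's lemma. By the Hahn–Banach theorem there is $\beta^{(N)}\in\mathbb C^N$ with
$$\sum a_n\beta_n^{(N)}=[a^{(N)}],\qquad\Big|\sum\alpha_n\beta_n^{(N)}\Big|\le[\alpha]\quad\text{for all }\alpha\in\mathbb C^N.$$

Let $\|\alpha\|_2=1$, $h=\sum\varepsilon_n\alpha_ne^{in\theta}$ and $|\phi|\le\mathbf 1_E$. Apply the last inequality to $(\alpha_n\hat\phi(-n))$. Jensen's inequality and (4.6) give
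$$\Big|\int\phi\sum\alpha_n\beta_n^{(N)}e^{in\theta}dm\Big|\le\mathbb E\sup_s\int_{s+E}|h|\,dm\le2m(E)\,\mathbb E\sqrt{\log\frac{\int e^{|h|^2/4}dm}{m(E)}}\le2m(E)\sqrt{\log\frac2{m(E)}}.$$
Take for $E$ the set where the sum on the left exceeds $x$ in modulus, and choose $\phi$ to cancel its argument. We get $m(E)\le2e^{-x^2/4}$, so $\|\beta^{(N)}\|_*\le C$. Choose $N_l$ with $[a^{(N_l)}]\ge4^l$. Then $\beta'=\sum_{l\ge1}2^{-l}|\beta^{(N_l)}|$ satisfies $\|\beta'\|_*\le C$ and $\sum|a_n|\beta_n'=\infty$.

Next put $\beta_n''=|a_n|/\sigma_n$, with $0/0=0$. The part of $\sum\alpha_n\beta_n''e^{in\theta}$ with $2^j\le n<2^{j+1}$ is bounded by the $\ell^2$ norm $x_j$ of $\alpha$ on this block. Let $h_j$ be its real part. Every nonempty product of distinct $h_j$ with indices of one parity has integral zero. The inequality $e^{sh_j}\le\cosh(sx_j)+(h_j/x_j)\sinh(sx_j)$ therefore gives
$$\int e^{s\sum h_j}dm\le e^{s^2\|\alpha\|_2^2/2},\qquad s\in\mathbb R,$$
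where the sum is over one parity. The same holds for imaginary parts. Hence $\|\beta''\|_*\le C$, and $\beta=c(\beta'+\beta'')$ has the required properties. ∎

### 4.5. A large deviation estimate on spread sets

Let $b$ be subgaussian. For a finite set $G$ of indices, put
$$t_G=\sum_{n\in G}|b_n|^2,\qquad P_G(\theta)=\sum_{n\in G}\varepsilon_nb_ne^{in\theta}.$$
Let $\eta=10^{-12}$. A *cap* of $G$ of type $l\in\{1,2\}$ is a set of the form
$$\Big\{\theta:\operatorname{Re}\sum_{n\in G}\omega_n|b_n|^2e^{iln\theta}>\eta t_G\Big\},\qquad|\omega_n|=1.$$
A set $E$ of positive measure is *$\tau$-spread* for $G$ if every cap of $G$ contains at most the fraction $e^{-\tau}$ of $E$.

**Lemma 4.4.** *There are absolute constants $q_0,c>0$ with the following property. Let $E$ be $\tau$-spread for $G$, let $y\in\mathbb C$, and suppose that $q=4|y|^2/t_G$ satisfies $q_0\le q\le\min(\tau,t_G/4)$. Then, with probability at least $1-e^{-cq}$,*
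$$m\{\theta\in E:|P_G(\theta)-y|\le|y|/10\}\ge e^{-3q}m(E).$$

*Proof.* We use a second moment bound for a Riesz product and improve it by concentration, a device due to Frieze [3].

The set where $|\sum_Gb_n^2e^{2in\theta}|>2\eta t_G$ is covered by four caps. Remove it from $E$, and let $\nu$ be the uniform probability measure on the rest, which is at least half of $E$. Every cap has $\nu$-measure at most $2e^{-\tau}$. Put $\lambda=2y/t_G$, so that $|\lambda|\le1/2$ and $|\lambda|^2t_G=q$. Define
$$h_n(\theta)=\operatorname{Re}(\bar\lambda b_ne^{in\theta}),\qquad L_\theta=\prod_{n\in G}(1+\varepsilon_nh_n(\theta)),\qquad Z=\int L_\theta\,d\nu(\theta).$$

We have $\mathbb EZ=1$ and $\mathbb EL_\theta L_{\theta'}\le\exp\sum h_n(\theta)h_n(\theta')$. Here
$$\sum h_n(\theta)h_n(\theta')=\tfrac12\operatorname{Re}\Big(|\lambda|^2\sum|b_n|^2e^{in(\theta-\theta')}+\bar\lambda^2\sum b_n^2e^{in(\theta+\theta')}\Big).$$
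This is always at most $q$. For fixed $\theta'$, it is at most $\eta q$ outside two caps. Hence $\mathbb EZ^2\le e^{\eta q}+4e^{q-\tau}\le5e^{\eta q}$. By the Paley–Zygmund inequality, $\mathbb P[Z\ge1/2]\ge e^{-\eta q}/20$.

Since $1+\varepsilon h=\sqrt{1-h^2}\,e^{\varepsilon\operatorname{artanh}h}$, the variable $\log Z$ is a convex function of the signs with Lipschitz constant at most $2\sqrt q$. Apply (4.5) with $x=9\sqrt\eta\,q$. For large $q$ it shows first that the median of $\log Z$ is at least $-\log2-x$, and then that
$$\mathbb P[Z<e^{-19\sqrt\eta\,q}]\le4e^{-\eta q}.\tag{4.12}$$

Call $\theta$ bad if $|P_G(\theta)-y|>|y|/10$ or $L_\theta>e^{2q}$. Under the measure $L_\theta\,d\mathbb P$ the signs are independent with means $h_n(\theta)$. The mean of $P_G(\theta)$ is then $y+\bar y\,t_G^{-1}\sum b_n^2e^{2in\theta}$, which is within $|y|/20$ of $y$ for $\nu$-almost every $\theta$. By (4.6) and the bound $\mathbb EL_\theta^2\le e^q$,
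$$\mathbb E[L_\theta;\ \theta\text{ is bad}]\le4e^{-q/6400}+e^{-q}.$$
Thus, outside an event of probability $5e^{-cq}$, the bad points contribute at most $e^{-q/10^4}$ to $Z$. Outside the event in (4.12), the other points then contribute at least $e^{-q/10^4}$. Their $\nu$-measure is at least $e^{-2q-q/10^4}\ge2e^{-3q}$. ∎

### 4.6. Prescribing the value of a polynomial

Put $\gamma=\eta^2/20$. It is essential that the error $t^{0.35}$ in the next statement is much smaller than the standard deviation $\sqrt t$.

**Proposition 4.5.** *Let $b$ be subgaussian, let $A$ be a finite set of indices, and put $t=t_A$, $P=P_A$ and $N=\max A$. Assume that $t$ exceeds an absolute constant, that $m(E)\ge e^{-\gamma t}$, and that $|y|\le\gamma t$. With probability at least $1-\exp(-t^{0.01})$, the set of $\theta\in E$ such that*
$$|P(\theta)-y|\le t^{0.35},\qquad|-iP'(\theta)-\bar ny|\le\bar n|y|/2+Nt^{0.85}\ \text{ for some }\bar n\in[\min A,N]\tag{4.13}$$
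*has measure at least $e^{-2\gamma t}$.*

*Proof.* Put $J=\lfloor t^{1/3}\rfloor$, $s=t^{0.34}$ and $\tau=\gamma t/(4J)$. Since $|b_n|\le1$, we can split $A$ into $4J$ consecutive groups $G$ with $t/(5J)\le t_G\le t/(3J)$.

We reveal the signs group by group and shrink $E$, keeping the same name for it. An operation has *cost* at most $x$ if it retains at least the fraction $e^{-x}$ of $E$. We also maintain a *position* $z\in\mathbb C$, initially $0$, such that the sum of the revealed $P_G$ is within $1$ of $z$ on $E$. An unrevealed group is either free or frozen. At the start all groups are free. We use two operations.

*Cleaning.* While $E$ fails to be $\tau$-spread for some free group, intersect $E$ with a cap which violates the condition, and freeze that group. No signs are revealed. Each freezing costs at most $\tau$. (This resembles the density restoring procedure of [4].)

*A move by $y'$.* Reveal a free group $G$, and apply Lemma 4.4 with target $y'$ if $|y'|\ge s$, and with target $s$ otherwise. Keep the points where $|P_G-y'|\le|y'|/10+3s$. By the pigeonhole principle, at a further cost of $3\log t$, confine the revealed sum to a disk of radius $1$. Its center is the new position, and it is within $|y'|/10+4s$ of $z+y'$. The move costs at most $3q+3\log t$, where
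$$t^{0.013}\le q\le20J\max(|y'|,s)^2/t.$$
If the hypotheses of Lemma 4.4 hold, the move fails with conditional probability at most $\exp(-ct^{0.013})$.

*First phase.* For $j=1,\ldots,J$, clean and then move by $jy/J-z$. Finish by cleaning once more. By induction, the position after the $j$th move is within $|y|/(9J)+5s$ of $jy/J$. Hence $|y'|\le2\gamma t/J$ and $q\le80\gamma^2t/J\le\min(\tau,t_G/4)$, so that Lemma 4.4 applies. These moves cost at most $240\gamma^2t+3J\log t\le\gamma t/4$ in total. Each group used in them satisfies
$$|P_G-y/J|\le|y|/(2J)+11s\quad\text{on }E.\tag{4.14}$$

We check that free groups never run out. Suppose that at some moment $2J$ groups are frozen. At that moment $m(E)\ge e^{-\gamma t-2J\tau-\gamma t/4}=e^{-7\gamma t/4}$. At least $J$ of the caps used have the same type $l$, and the weights $t_G$ of their groups have a sum $t'\ge t/5$. Add the inequalities defining these caps, and apply (4.11) with $\alpha_n=\omega_n\bar b_n$. Since $\theta\mapsto l\theta$ preserves $m$, we obtain
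$$m(E)\le2e^{-\eta^2t'}\le2e^{-4\gamma t},$$
a contradiction. So the first phase ends with $m(E)\ge e^{-7\gamma t/4}$ and with at least $J$ free groups, and $E$ is $\tau$-spread for each of them.

*Second phase.* Reserve $\lceil\log t\rceil$ free groups. Call the other unrevealed groups idle, and reveal them. By (4.6) and Markov's inequality, outside an event of probability $\exp(-t^{0.012})$, the bounds
$$|P_G|\le s\ \text{ for every idle }G,\qquad\Big|\sum_{G\text{ idle}}P_G\Big|\le t^{0.51}\tag{4.15}$$
hold on at least half of $E$. Keep this part, and update the position at a cost of $3\log t$. Now $|z-y|\le\gamma t/J$.

Use the reserved groups one after another, each time moving by $y-z$. After $j$ such moves, $|z-y|\le10^{-j}\gamma t/J+5s$. The total cost of the second phase is therefore at most
$$130\gamma^2t/J+t^{0.02}\le\tau/2.$$
It follows by induction that $E$ stays $\tau/2$-spread for the reserved groups, and that each of these moves has $q\le\tau/2\le t_G/4$. Thus Lemma 4.4 applies to all of them. At the end $|P-y|\le7s\le t^{0.35}$ on $E$. Also, $|P_G|\le t/J$ on $E$ for each reserved group.

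*The derivative.* Put $n_G=\min G$ and write
$$-iP'=\sum_Gn_GP_G+Q,\qquad Q(\theta)=\sum_G\sum_{n\in G}(n-n_G)\varepsilon_nb_ne^{in\theta}.$$
The variance of $Q(\theta)$ is at most $N^2t/(3J)$, because the groups are consecutive. By (4.6), $\mathbb E\,m\{|Q|>Nt^{0.84}\}\le e^{-2t}$. Outside an event of probability $e^{-t}$, this set has measure at most $e^{-t}$, and we remove it from $E$. What remains has measure at least $e^{-2\gamma t}$.

Let $\bar n$ be the average of $n_G$ over the $J$ groups used in the first phase. By (4.14) and (4.15),
$$|-iP'-\bar ny|\le\bar n|y|/2+N\big(15Js+\lceil\log t\rceil t/J+t^{0.84}\big)$$
on $E$. This gives (4.13). The failure probabilities add up to less than $\exp(-t^{0.01})$. ∎

### 4.7. Approximate solutions of $F=p$

Let $\mathcal K$ be the set of polynomials of degree at most $d$ whose coefficients have moduli summing to at most $d$. Put $L=100(d+6)$.

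**Levels.** Take $\beta$ from Lemma 4.3. For $k\ge1$, the *level* $k$ consists of the indices $n$ with $2^k|a_n|\le\beta_n<2^{k+1}|a_n|$. Give such an index the weight $4^k|a_n|^2$, which is at most $1$. Since $a\in\ell^2$ and $\sum|a_n|\beta_n=\infty$, we have
$$\sum_k2^{-k}\,(\text{weight of level }k)=\infty.\tag{4.16}$$
We make three reductions, each of which preserves (4.16).

1. Replace a level of weight $x$ by a finite subset of weight between $\frac12\min(x,2^k)$ and $2^k$. Discard the levels of weight less than $2^{0.995k}$, and finitely many initial levels.

2. Split each remaining level into $2L+1$ consecutive parts, each carrying at least the fraction $1/(2L+2)$ of its weight. Every part has weight between $2^{0.99k}$ and $2^k$. Call the level *narrow* if in some part the ratio of the largest index to the smallest is at most $2^{k/20}$, and let $A_k$ be such a part. Otherwise call the level *wide*, and let $A_k,B_{k,1},\ldots,B_{k,L}$ be the parts numbered $1,3,\ldots,2L+1$. With $B_{k,0}=A_k$, a wide level satisfies
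$$\min B_{k,l}\ge2^{k/20}\max B_{k,l-1},\qquad1\le l\le L.\tag{4.17}$$
From now on the weight of level $k$ means the weight of $A_k$. Keep only the narrow levels or only the wide levels, so that (4.16) still holds.

3. Go through the levels in increasing order. Keep the first one, and afterward keep a level exactly when its weight is at least $100$ times that of the last one kept. The levels discarded after a kept level contribute to (4.16) at most $100$ times as much as that level does.

**Lists.** Put $C_0=\|F_0\|_2+\|a\|_2$ and $\Theta=\{\theta:|e^{i\theta}-\zeta|<\rho/2\}$. Define $K>0$ by $C_0^2/K^2=m(\Theta)/40$. A *list* is a finite sequence $k_1<\cdots<k_I$ of retained levels. All estimates below are for sufficiently large $k_1$. Let $t_i$ be the weight of $A_{k_i}$, and put
$$u_i=2^{k_i},\quad N_i=\max A_{k_i},\quad s_i=\frac{\gamma t_i}{100u_i},\quad\delta_i=u_i^{-0.65},\quad S_i(z)=\sum_{n\in A_{k_i}}\varepsilon_na_nz^n.$$
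Write $u=u_I$, $\delta=\delta_I$ and $S=\sum S_i$. Note that $N_i\ge t_i\ge u_i^{0.99}$. Define
$$D_0=K+d+10,\qquad\delta_0=0,\qquad D_i=(D_{i-1}+\delta_{i-1}-s_i)^++2\delta_i.$$
The list is *complete* if $D_I=2\delta_I$.

Any list, including the empty one, can be extended to a complete list as follows. Append consecutive retained levels, starting as far out as we wish, and stop when the positive part first vanishes. This happens eventually, by (4.16) and the convergence of $\sum2^{-0.65k}$. If the last value before the extension was $D_j$, then the appended $s_i$ have sum at most $D_j+1/2$.

Let $\mathcal N_i\subset\mathcal K$ be a $\delta_i$-net for the supremum norm on $\mathbb D$, with at most $u_i^{2d+2}$ elements.

**Lemma 4.6.** *Take the following deterministic data: a complete list; numbers $e_i\in\{0,1,-1\}$ with $\sum|e_i|s_i\le1$; a radius $r=e^{-1/N}$ with $N\ge\max N_i$; a function $g$ with $\|g\|_2\le C_0$; and a set $\Theta'\subset\Theta$ with $m(\Theta')\ge m(\Theta)/20$.*

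*With probability tending to 1 as $k_1\to\infty$, uniformly in these data, the following holds. For every $p_*\in\mathcal N_I$ there is $E(p_*)\subset\Theta'$ with $m(E(p_*))\ge e^{-u}$ such that, for $z=re^{i\theta}$ with $\theta\in E(p_*)$:*

- *(a) $|g(z)+S(z)-p_*(z)|\le2\delta$;*
- *(b) $|g+S|\le2u$ on $D(z,(1-r)/2)$;*
- *(c) $|zS_i'(z)|\le3N_is_i$ if $e_i=0$;*
- *(d) $e_i\operatorname{Re}(zS_i'(z))\ge N_iu_i^{-0.1}$ if $e_i\ne0$ and the levels are narrow.*

*Proof.* Let $\mathcal P$ denote the Poisson integral, and put
$$E_0=\{\theta\in\Theta':\mathcal P[|g|^2](re^{i\theta})\le K^2\}.$$
By Markov's inequality, $m(E_0)\ge m(\Theta)/40$. On the circle of radius $r$ consider
$$Y_i^p=g+\sum_{j\le i}S_j+\sum_{j>i}10e_js_j-p.$$
Since $|g|^2\le\mathcal P[|g|^2]$, we have $|Y_0^p|\le D_0$ on $E_0$ for all $p\in\mathcal K$. We construct inductively, for $p\in\mathcal N_i$, a set $E_i(p)$ of measure at least $e^{-2\gamma t_i}$ on which $|Y_i^p|\le D_i$. It will depend only on the signs in $A_{k_1},\ldots,A_{k_i}$.

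Given $p\in\mathcal N_i$, choose $p'\in\mathcal N_{i-1}$ within $\delta_{i-1}$ of $p$. Then $|Y_{i-1}^p|\le D_{i-1}+\delta_{i-1}\le D_0+1$ on $E_{i-1}(p')$. For $i=1$ use $E_0$ instead. On a subset $E$ of relative measure at least $u_i^{-2}$, the function $Y_{i-1}^p$ is within $\delta_i$ of a constant $x$ with $|x|\le D_{i-1}+\delta_{i-1}$. Since $t_i\ge100t_{i-1}$ for $i>1$, we have $m(E)\ge e^{-\gamma t_i/8}$. Put
$$y_i=10e_is_i-x\min(1,s_i/|x|),$$
where the last term is zero if $x=0$.

The sequence $b_n=u_ia_nr^n$, $n\in A_{k_i}$, is dominated by $\beta$, and $t_i/8\le\sum|b_n|^2\le t_i$. Also $|u_iy_i|\le11u_is_i\le\gamma t_i/8$. Proposition 4.5 applies conditionally on the earlier signs. It gives a set $E_i(p)\subset E$ of the required measure on which
$$|S_i-y_i|\le\delta_i,\qquad|zS_i'(z)-\bar ny_i|\le\bar n|y_i|/2+N_iu_i^{-0.15},$$
with $\min A_{k_i}\le\bar n\le N_i$.

The first inequality gives $|Y_i^p|\le D_i$. Since $s_i\ge cu_i^{-0.01}$, the second gives (c). If $e_i\ne0$ and the level is narrow, it gives
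$$e_i\operatorname{Re}(zS_i'(z))\ge3.5\,\bar ns_i-N_iu_i^{-0.15}\ge cN_iu_i^{-0.06}-N_iu_i^{-0.15},$$
which implies (d). The total failure probability is at most $\sum_iu_i^{2d+2}\exp(-(t_i/8)^{0.01})$, which tends to $0$. The sets are nested along the construction and the list is complete. Hence (a), (c) and (d) hold on $E_I(p_*)$.

Finally, Jensen's inequality and (4.6) give
$$\mathbb E\int\exp\big(\mathcal P[|S|^2](re^{i\theta})/(4C_0^2)\big)\,dm\le2.$$
With probability tending to $1$, the set where $\mathcal P[|S|^2]>u^2$ therefore has measure less than $e^{-u}$. Let $E(p_*)$ be $E_I(p_*)$ with this set removed. By Harnack's inequality, $|g+S|\le\sqrt3(K+u)\le2u$ on the disk in (b). ∎

### 4.8. Completion of the proof of Theorem 2.5

For each large retained level $k_1$ we construct an event $\mathcal G(k_1)$ of probability at least $1/30$ with the following property:

> $(*)$ If (4.7) holds and some $p\in\mathcal K$ is omitted, then only finitely many of the events $\mathcal G(k_1)$ occur.

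This is enough. Infinitely many of these events occur with probability at least $1/30$. So the probability that some $p\in\mathcal K$ is omitted is at most $29/30$. Letting $d\to\infty$, we get the same bound for the event that some polynomial is omitted. This is a tail event of the signs, and hence it has probability $0$.

In the first two cases below we apply Lemma 4.6 with $g=F-S$, conditionally on the signs which do not occur in $S$. Suppose that its conclusion holds and that $p\in\mathcal K$ is omitted. Choose $p_*\in\mathcal N_I$ within $\delta$ of $p$, and let $z=re^{i\theta}$ with $\theta\in E(p_*)$. The function $f=F-p$ satisfies $0<|f|\le3u$ on $D(z,(1-r)/2)\subset U$, and $|f(z)|\le3\delta$. The gradient estimate for the nonnegative harmonic function $\log(3u/|f|)$ gives
$$(1-r)|f'(z)|\le4|f(z)|\log\frac{3u}{|f(z)|}\le12\delta\log\frac u\delta.$$
Since $|p'|\le d^2$ and $N\ge u^{0.99}$, it follows that
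$$|F'(z)|\le Nu^{-0.6}.\tag{4.18}$$

**Case 1: narrow levels.** Form a complete list starting at $k_1$, and let $N'$ be its largest index $N_i$. Extend it to a second complete list, starting so far out that $u^{0.89}\ge6(D_0+1)N'$. The $s_i$ have sum at most $D_0+1$ in the first part and at most $1$ in the second. Put $N=\max N_i$. This maximum is attained in the second part.

Given $g$, choose $e\in\{1,-1\}$ such that
$$\Theta'=\{\theta\in\Theta:e\operatorname{Re}(re^{i\theta}g'(re^{i\theta}))\ge0\}$$
contains at least half of $\Theta$. Put $e_i=0$ in the first part and $e_i=e$ in the second. Let $\mathcal G(k_1)$ be the event of Lemma 4.6. On this event, (c) and (d) give
$$e\operatorname{Re}(zF'(z))\ge Nu^{-0.1}-3(D_0+1)N'\ge\tfrac12Nu^{-0.1}.$$
This contradicts (4.18), and $(*)$ follows.

In the remaining two cases the levels are wide. Form a complete list starting at $k_1$, with $\sum s_i\le D_0+1$, and put all $e_i=0$. Let $N'=\max N_i$. Let $k$ be the level at which this maximum is attained, and put $v=2^k$ and $B_l=B_{k,l}$. Then $2^{k_1}\le v\le u$. The sets $B_1,\ldots,B_L$ lie above all indices occurring in $S$.

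**Case 2: wide levels, $u>v^2$.** Put $n_*=\min B_L$ and $N=2n_*$. By (4.17), $N'\le Nv^{-30}$. By Lemma 4.3, $\sigma_{n_*}\ge c|a_{n_*}|/\beta_{n_*}\ge c/v$. The dyadic block containing $n_*$ lies in $(N/4,N)$. Hence, for $|z|=r$, the variable $zg'(z)$ is a constant plus a Rademacher sum with standard deviation at least $c_1N/v$, for some $c_1>0$.

By the Paley–Zygmund inequality and symmetry,
$$\mathbb P[|zg'(z)|\ge c_1N/(2v)]\ge3/32.$$
Let $\Theta'$ be the set of $\theta\in\Theta$ at which this lower bound for $|zg'(z)|$ holds. With probability at least $3/32-1/20>1/25$, we have $m(\Theta')\ge m(\Theta)/20$.

Let $\mathcal G(k_1)$ be the event that this happens and that the conclusion of Lemma 4.6 holds. Its probability is at least $1/30$ for large $k_1$. On it, (c) gives
$$|F'(z)|\ge\frac{c_1N}{2v}-3(D_0+1)Nv^{-30}\ge cNu^{-1/2}.$$
Again this contradicts (4.18).

**Case 3: wide levels, $u\le v^2$.** Put $N=N'$, $\Theta'=\Theta$ and
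$$H_l(z)=\sum_{n\in B_l}\varepsilon_na_nz^n,\qquad H=H_1+\cdots+H_L,\qquad g=F-S-H.$$
Apply Lemma 4.6 conditionally on $g$. The event of that lemma and the sets $E(p_*)$ do not depend on the signs in $H$. We work on this event.

Put $\delta'=v^{-0.6}$ and $r_l=\exp(-1/\max B_l)$ for $0\le l\le L$, so that $r_0=r$. For $p_*\in\mathcal N_I$, start a Brownian motion $W$ at $re^{i\theta}$, with $\theta$ uniform on $E(p_*)$. Let $z_l$ be the point at which it first hits the circle of radius $r_l$. Call the path *exceptional* if
$$|H(z_0)|>\delta\qquad\text{or}\qquad|F(z_l)-p_*(z_l)|\le2\delta'\ \text{ for all }1\le l\le L.$$

Condition on the path and on the signs not in $H$. By (4.17) and Chebyshev's inequality, for $0\le l<L$,
$$\mathbb P\Big[\Big|\sum_{j>l}H_j(z_l)\Big|>\delta\Big]\le C_0^2\delta^{-2}\exp(-2v^{1/20}).$$
Outside these events, an exceptional path satisfies
$$|(g+S-p_*+H_1+\cdots+H_l)(z_l)|\le3\delta',\qquad1\le l\le L.$$
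The terms of $H_l(z_l)$ have modulus at most $1/v$, and the sum of their squared moduli is at least $v^{-1.01}/8$. By (4.4), the $l$th inequality has probability at most $Cv^{-0.095}$, given $H_1,\ldots,H_{l-1}$. Hence the path is exceptional with probability at most
$$v^{-0.09L}\le u^{-4.5d-27}.$$

Let $\pi(p_*)$ be the conditional probability that the path is exceptional, given all the signs. Let $\mathcal G(k_1)$ be the event that the conclusion of Lemma 4.6 holds and that $\pi(p_*)\le u^{-9}$ for all $p_*\in\mathcal N_I$. By Markov's inequality and the union bound, its probability tends to $1$.

Now fix an outcome in $\mathcal G(k_1)$ for which (4.7) holds and some $p\in\mathcal K$ is omitted. Put $f=F-p$, and choose $p_*\in\mathcal N_I$ within $\delta$ of $p$. By (4.7) there is $r_*\in(r_L,1)$ with $M(r_*)\le M_*$, where $M_*<\infty$ does not depend on $k_1$. The function $\varphi=\log(\delta'/|f|)$ is harmonic in $U$. With probability at least $1/2$ the starting point satisfies $|H(z_0)|\le\delta$. For such a point (a) gives $|f(z_0)|\le4\delta$, and thus
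$$\varphi(z_0)\ge0.05\log v-\log4.$$

From these starting points, run $W$ until the first time $T'$ at which it leaves $V_{r_*}$ or reaches $\{\varphi=0\}$. Then $0\le\varphi(W_{T'})\le\log^-|f(W_{T'})|$. We estimate the expectation of $\varphi(W_{T'})$ in three parts.

- Paths with $|W_{T'}|<r_*$ contribute at most $C_f$, by (4.10).
- A path with $|W_{T'}|=r_*$ has passed through $z_1,\ldots,z_L$ while $|f|\le\delta'$, so it is exceptional. Those with $\varphi(W_{T'})\le u^8$ therefore contribute at most $u^8\pi(p_*)\le1$.
- By rotational invariance of Brownian motion, the hitting distribution of the circle of radius $r_*$ has density at most $1/m(E(p_*))\le e^u$ with respect to $m$. For $x>u^8$ we have $x\le e^{-u}\Psi(x)$. So the remaining paths contribute at most $M(r_*)\le M_*$.

Optional stopping now gives
$$\tfrac12(0.05\log v-\log4)\le C_f+1+M_*.$$
The right-hand side does not depend on $k_1$, whereas $v\ge2^{k_1}$. This is impossible for large $k_1$. Together with Case 2, it proves $(*)$ for wide levels and completes the proof of Theorem 2.5. ∎
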